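\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{problem}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Special Lagrangian level sets]{Special Lagrangian level sets of complexified Morse functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a real quintic polynomial on $\R^4$ whose zero level is a nodal threefold, the nodes being real critical points of index two. Each node of the real level set can be resolved in two ways, and real deformations cannot always make these choices independently. We show that every choice is realized by an embedded special Lagrangian in the fiber of the complexification over a small imaginary value, with its Ricci-flat metric. For one polynomial with 36 nodes, this gives an open set of smooth quintic threefolds containing a special Lagrangian which is a closed hyperbolic 3-manifold.
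\end{abstract}

\maketitle

\section{Introduction}

The real level sets of a Morse function change by surgery at each critical value, while the regular level sets of its complexification all look alike. We use this contrast to construct calibrated submanifolds.

Let $F$ be a real polynomial of degree five on $\R^4$, and let $X_t\subset\CP^4$ be the closure of the complex level set $\{F=t\}$. When it is smooth, the quintic threefold $X_t$ carries the holomorphic volume form $\Omega_t=\operatorname{Res}\,dx/(F-t)$ and a unique Ricci-flat K\"ahler form $\omega_t$ in the hyperplane class. A 3-manifold $L\subset X_t$ is \emph{special Lagrangian} if $\omega_t$ and $\Im(e^{-i\theta}\Omega_t)$ vanish on $L$, for some constant $\theta$. For real $t$, the real locus is an example.

Little is known about the possible topology of $L$. Smooth hypersurfaces of degree at most four in $\CP^4$ contain no closed hyperbolic Lagrangian, by a theorem of Viterbo and Eliashberg \cite{Kh,EGH}. In the quintic, on the other hand, Jockers, Morrison and Walcher predicted from mirror symmetry that hyperbolic Lagrangians do occur (see \cite{Ha2}). The branes of the physical theory are special Lagrangian, so one is led to the following question.

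\begin{problem}\label{prob}
Does some smooth quintic threefold, with its Ricci-flat metric, contain an embedded special Lagrangian diffeomorphic to a closed hyperbolic 3-manifold?
\end{problem}

\begin{thmA}
There is a closed hyperbolic 3-manifold $N$, and a nonempty open subset of the space of smooth quintic threefolds, such that each quintic in this subset contains an embedded special Lagrangian diffeomorphic to $N$ for its Ricci-flat metric.
\end{thmA}

The idea comes from Johns' model for a complexified Morse function \cite{J}, in which one regular fiber contains all the real level sets as Lagrangian submanifolds. The level on one side of a critical value is obtained from the level on the other side by surgery with the vanishing sphere. The two are compared by transport along a half circle around the critical value. We stop halfway along this half circle. There the local models of both levels are special Lagrangian, with the same phase. Since the surgery is local, it can be performed at some critical points and not at others.

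To state this precisely, call a pair $(F,N_0)$ \emph{admissible} if:
\begin{itemize}
\item the singular points $p_1,\dots,p_k$ of $X_0$ all lie in $\R^4$, and are nondegenerate critical points of $F$ of Morse index $2$;
\item $N_0$ is a compact component of $F^{-1}(0)\cap\R^4$ containing all the $p_i$, and $N_0\setminus\{p_1,\dots,p_k\}$ is connected.
\end{itemize}
Then $X_t$ is smooth for small $t\neq0$. Near $p_i$ the set $N_0$ is a cone on a torus. The real levels just above and just below $0$ replace this cone by two different solid tori. For $\sigma\in\{+,-\}^k$, let $N(\sigma)$ be the closed manifold obtained by making the replacement of sign $\sigma_i$ at $p_i$. Equivalently, $N(\sigma)$ is the part of $\{F=\nu G\}$ near $N_0$, where $\nu>0$ is small and $G$ is any smooth function with sign $\sigma_i$ at $p_i$.

\begin{thmB}
Let $(F,N_0)$ be admissible and let $\tau>0$ be sufficiently small. Then for each of the $2^k$ sign vectors $\sigma$, the quintic $(X_{i\tau},\omega_{i\tau})$ contains an embedded special Lagrangian diffeomorphic to $N(\sigma)$.
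\end{thmB}

Theorem B appears below as Theorem \ref{main}, and Theorem A is deduced in \S\ref{proofA}.

\begin{remark}
For real plane curves, Brusotti's theorem \cite{Bru} says that nodes can be resolved independently by real deformations. This fails for quintic threefolds, and Theorem B is a substitute for it. The sign vector used for Theorem A is one that no real quintic $G$ can produce (Remark \ref{jacobi}).
\end{remark}

\begin{remark}
The quintics in Theorem A lie near a nodal one, and we prove nothing about special Lagrangians in the others. We do not claim that $N$ is the particular brane expected to be mirror to the van Geemen lines.
\end{remark}

\subsection{Overview}
There are two independent steps. The first is topological. We write down an admissible $F$ with 36 nodes, and a sign vector for which $N(\sigma)$ is the double of the complement of a knotted pair of pants in $S^3$. An order three symmetry reduces the description of this pair of pants to a curve of slope $3/2$ on a sphere with four marked points. From this we check the hypotheses of Thurston's hyperbolization theorem.

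The second step is analytic. We glue the local models into $N_0$ and perturb the result to a special Lagrangian. The Ricci-flat metric must be known accurately enough for this, so we obtain it by gluing as well. Both perturbations are governed by the scalar Laplacian, and one weighted estimate serves for both.

\subsection{Organization}
\begin{itemize}
\item[\S\ref{local}] We describe the two special Lagrangian solid tori in the local model.
\item[\S\ref{poly}] We construct $F$ and the resolution $N$.
\item[\S\ref{top}] We prove that $N$ is hyperbolic.
\item[\S\ref{metric}] We construct the Ricci-flat metric on $X_t$, with estimates.
\item[\S\ref{slag}] We construct $N(\sigma)\subset X_t$ and prove Theorems A and B.
\end{itemize}

\subsection{Motivations and earlier work}
Walcher \cite{W} found that D-brane superpotentials on the mirror quintic have coefficients in number fields. Hyperbolic Lagrangians would account for such fields through their invariant trace fields. The closest geometric results are those of Haney \cite{Ha1,Ha2}. His hyperbolic Lagrangians are cusped, they give singular or immersed Lagrangians in the quintic, and they are not known to be special. Mak and Ruddat \cite{MR} construct many closed Lagrangians in mirror quintics from tropical curves, again without the special condition.

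The standard closed special Lagrangians in compact Calabi--Yau threefolds are real loci, as in \cite{Bry,CPS}, and the vanishing spheres of Hein and Sun \cite{HS}. Real loci of nodal threefolds, viewed as special Lagrangians with torus cone points, appear in work of Imagi \cite{Im}.

Our analysis follows known patterns. The local models belong to the symmetric families of \cite{An,IM}. The gluing of metrics follows \cite{Sp,BR} and the appendix of \cite{HS}. Desingularization of special Lagrangian cones is due to Joyce \cite{Jo}, and Chan \cite{Ch} desingularizes the ambient space at the same time. We include the estimates because we need them on the given projective varieties $X_t$. The two substantial results used without proof are the theorem of Hein and Sun quoted in \S\ref{normal} and the theorem of Thurston quoted in \S\ref{hyp}.

\section{The local model}\label{local}

Write $w=(w',w'')\in\C^2\times\C^2$, and set
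$$q(w)=w_1^2+w_2^2-w_3^2-w_4^2,\qquad V_t=q^{-1}(t),\qquad \Omega_t^{loc}=\operatorname{Res}\frac{dw}{q-t}.$$
We normalize $d^c$ by $dd^c=i\partial\bar\partial$.

\subsection{Solid tori over paths}
Let $t\ne0$ and put $u=w_1^2+w_2^2$. Let $\gamma$ be a properly embedded ray in the $u$-plane which starts at $0$ or $t$, is straight near its start, and avoids both points afterwards. Define
$$L_\gamma=\{(\sqrt u\,e',\ \sqrt{u-t}\,e''):\ u\in\gamma,\ e',e''\in S^1\subset\R^2\}\subset V_t .$$
The choice of square roots does not matter. Let $\vartheta',\vartheta''$ be the angles of $e',e''$.

\begin{lemma}\label{paths}
$L_\gamma$ is an embedded open solid torus. If $\varphi$ is a smooth function of $|w|^2$, then $d^c\varphi|_{L_\gamma}$ is the differential of a function of $u$. Moreover
$$\Omega_t^{loc}|_{L_\gamma}=\pm\tfrac14\,du\wedge d\vartheta'\wedge d\vartheta''.$$
\end{lemma}

\begin{proof}
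Suppose $\gamma$ starts at $t$ in the direction $c$. Near its start, $L_\gamma$ is parametrized by $S^1\times\R^2$ via $(e',y)\mapsto(\sqrt{t+c|y|^2}\,e',\sqrt c\,y)$. The other case is symmetric.

On $L_\gamma$ we have $|w|^2=|u|+|u-t|$ and
\begin{equation}\label{dc}
\Im\textstyle\sum_j\bar w_j\,dw_j=\tfrac12|u|\,d\arg u+\tfrac12|u-t|\,d\arg(u-t).
\end{equation}
Both are pulled back from the interval $\gamma$, which proves the second claim. The third follows from $dw_1\wedge dw_2=\frac12\,du\wedge d\vartheta'$ and the analogous formula for $w''$.
\end{proof}

Consider the horizontal rays $\gamma_+=t+[0,\infty)$ and $\gamma_-=[0,\infty)$. For $t>0$, $L_{\gamma_+}$ is the real level set of $q$, and $\gamma_-$ is not allowed because it runs into $t$. For $t<0$ the roles are reversed. For $t\notin\R$ both rays are allowed. By Lemma \ref{paths}, both solid tori are then special Lagrangian of phase zero, for any K\"ahler form whose potential is a function of $|w|^2$.

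The vanishing sphere lies over the segment $[0,t]$, and it meets $L_{\gamma_+}$ in the core circle. Up to Lagrangian isotopy, $L_{\gamma_-}$ is the surgery of the two along this circle, as in \cite[\S2.2]{J}.

\subsection{The Stenzel metric}
Put $r=|w|^{2/3}$ and $s=|t|^{1/3}$, so that $r\ge s$ on $V_t$. We write $T=O(E)$ if $|\nabla^jT|\lesssim E\,r^{-j}$ for all $j$ up to a large fixed order. Constants implicit in $\lesssim$ never depend on $t$.

The potential $\varphi_0=r^2$ defines a Ricci-flat cone metric on $V_0$. By \cite{CdO,St}, $V_t$ has a complete Ricci-flat metric with potential
\begin{equation}\label{stenzel}
\varphi_t=s^2\kappa(r^3/s^3)=r^2+O\big(r^2(s/r)^3\big),
\end{equation}
where $\kappa$ is a fixed smooth function. The ratio of $(dd^c\varphi_t)^3$ to $i\,\Omega_t^{loc}\wedge\overline{\Omega_t^{loc}}$ is a constant, the same for all $t$ including $0$. The map
\begin{equation}\label{Phi}
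\Phi_t(w)=\Big(w'+\frac{t\,\bar w'}{2|w|^2},\ \ w''-\frac{t\,\bar w''}{2|w|^2}\Big)
\end{equation}
identifies $V_0\cap\{r\ge2s\}$ with the end of $V_t$. Under it, the complex structures, metrics and volume forms differ by $O((s/r)^3)$.

The real cone is $\{w\in\R^4:|w'|=|w''|\}$. Its points with $|w'|=a$ are mapped by $\Phi_t$ onto the torus over $u=a^2+t/2+t^2/(16a^2)$. So for $t=i\tau$, the image of the real cone lies over the horizontal line $\Im u=\tau/2$.

\section{Construction of the polynomial $F$}\label{poly}

Write points of $\R^4$ as $(z,x,y)\in\C\times\R\times\R$, and put
\begin{gather*}
Q=|z|^2+x^2+y^2-1,\qquad C=\Re z^3-x^2+y^2,\\
f=(16x^2-1)(8x-1),\qquad g=16y^2-1,\qquad J=\Im(z^3)\,f'(x)\,g'(y).
\end{gather*}
In $S^3=\{Q=0\}$, let $\Sigma=\{C=0\}$, $H_1=\{C\ge0\}$ and $H_2=\{C\le0\}$.

The surface $\Sigma$ is cut out transversely. Indeed, suppose $dC=\mu\,dQ$ at a point of $\Sigma$. Evaluating on $(z,0,0)$ and $(0,x,y)$ gives $\mu(2|z|^2+3x^2+3y^2)=0$. Hence $dC=0$, which happens only at the origin.

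\subsection{The quotient of $\Sigma$}\label{quot}
Let $\Z_3$ act by rotating $z$. We denote quotients by a bar, and put $Z=z^3$. With $c=x^2-y^2$ and $\rho=1-x^2-y^2$, the surface $\bar\Sigma$ is given by
$$\Re Z=c,\qquad \Im Z=\pm\sqrt{\rho^3-c^2},\qquad (x,y)\in K=\{c^2\le\rho^3\}.$$
The region $K$ is a star-shaped disk. Its boundary meets the unit circle in the four \emph{corners} $(\pm1,\pm1)/\sqrt2$, which divide it into top, bottom, left and right edges. Thus $\bar\Sigma$ is a sphere, made of a front copy ($\Im Z\geq0$) and a back copy of $K$. The triple cover $\Sigma\to\bar\Sigma$ is branched at the corners, so $\Sigma$ has genus two.

The square $[-\frac14,\frac14]^2$ lies in the interior of $K$. For $|x_0|\le\frac14$, the function $\rho^3-c^2$ on the line $x=x_0$ is positive for $|y|\le|x_0|$, and has negative derivative in $|y|$ afterwards. So this line meets $K$ in one segment, which joins the bottom and top edges transversely. The same holds with $x$ and $y$ exchanged.

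Consequently $\{f=0\}$ and $\{g=0\}$ are smooth curves on $\Sigma$. They cross transversely at $3\cdot2\cdot6=36$ points $p_i$, and $J(p_i)\neq0$.

\subsection{A model in $S^3\times\R$}
Put $P_\nu=fg+\nu J$. For small $\nu>0$, the curve $\Gamma=\Sigma\cap\{P_\nu=0\}$ is a smoothing of $\{fg=0\}$. It divides $\Sigma$ into $\Sigma_\pm=\{\pm P_\nu\ge0\}$. Define
$$Y=H_1\cup_{\Sigma_+}H_2,$$
that is, $S^3$ cut open along $\Sigma_-$. Let $N$ be the double of $Y$. It is closed and connected. Finally, let
$$M_{\eta,\nu}=\{(p,v)\in S^3\times\R:\ v\,(v-C(p))=\eta P_\nu(p)\}.$$

\begin{lemma}\label{model}
For all sufficiently small $\eta>0$ and $\nu>0$, the hypersurface $M_{\eta,\nu}$ is smooth and diffeomorphic to $N$. The hypersurface $M_{\eta,0}$ is singular exactly at the points $(p_i,0)$.
\end{lemma}

\begin{proof}
At a singular point we have $2v=C$, and
$$C^2+4\eta P_\nu=0,\qquad C\,dC+2\eta\,dP_\nu=0\quad\text{on }S^3 .$$
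Take a sequence of such points with $\eta,\nu\to0$. The first equation shows that they approach $\Sigma$, where $dC\ne0$. The second then gives $C=O(\eta)$, so $P_\nu=O(\eta)$. It also shows that $dP_\nu$ is a multiple of $dC$. Hence any limit is a singular point of $\{fg=0\}\subset\Sigma$, that is, one of the $p_i$.

Near $p_i$, use $(C,f,g)$ as coordinates. The second equation gives $f,g=O(\nu)$ and $C=O(\eta\nu)$. If $\nu=0$, the point is $p_i$. If $\nu>0$, the first equation reads $\eta\nu\,(J+O(\nu))=0$, which is impossible.

It follows that the manifolds $M_{\eta,\nu}$ with $\eta,\nu>0$ small are all diffeomorphic. So we may fix $\nu$ and let $\eta\to0$. The equation can be written $(2v-C)^2=C^2+4\eta P_\nu$, so $M_{\eta,\nu}$ is the double of $\{C^2+4\eta P_\nu\ge0\}\subset S^3$.

The complement of this region lies in a thin collar of $\Sigma$, with normal coordinate $C$. In the collar, deform $P_\nu$ linearly to the function which agrees with it on $\Sigma$ and is independent of $C$. No singular points arise for small $\eta$, since as above they would converge to a singular point of $\Gamma$. After the deformation the complement is $\{|C|<2\sqrt{-\eta P_\nu}\}$, a lens-shaped thickening of the interior of $\Sigma_-$. Removing it from $S^3$ gives $Y$.
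\end{proof}

\subsection{The quintic}

\begin{prop}\label{F}
There is an admissible pair $(F,N_0)$ with 36 nodes, and a sign vector $\sigma$, such that $N(\sigma)\cong N$.
\end{prop}

\begin{proof}
Fix a small $\eta$. For $\delta>0$ consider the quintic
$$F=Q\,(Q-\delta C)-\delta^2\eta\,fg .$$
Parametrize a shell around $S^3$ by $(p,v)\mapsto\sqrt{1+\delta v}\,p$ with $|v|\le2$, so that $Q=\delta v$. As $\delta\to0$, the function $F/\delta^2$ converges smoothly to $v(v-C)-\eta fg$. The zero set of this limit is $M_{\eta,0}$, which lies in $\{|v|<2\}$.

Near each $p_i$, the four factors $v,\ v-C,\ f,\ g$ are local coordinates, both in the limit and for small $\delta$. So each $p_i$ is a nondegenerate critical point of index $2$ on the zero level. Elsewhere in the shell the zero level is regular. Hence the topology of this level and of its resolutions does not depend on small $\delta\geq0$. Take $\sigma_i=\operatorname{sign}J(p_i)$. Then the resolution is $M_{\eta,\nu}\cong N$. The singular level $N_0$, minus its nodes, is the complement of 36 circles in $N$, so it is connected.

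It remains to control the complex singularities. Our $F$ has the form $A_2A_3-B_2B_3$, where subscripts denote degrees. By Bertini's theorem, a general quintic of this form is smooth away from the surface $\{A_2=B_2=0\}$. On that surface it is singular exactly where $A_3=B_3=0$, which happens at 36 points. This property holds on a nonempty Zariski open set of quadruples, so a small real perturbation of our four factors achieves it. The 36 transverse real solutions $p_i$ persist, and so they are all the singular points. The perturbation preserves the topology, for the same reason as before.
\end{proof}

\begin{remark}\label{jacobi}
The Jacobian determinant of $(Q,C,f,g)$ is $-6J$. So up to an overall sign, $\sigma_i$ is the sign of the Jacobian $\mathcal J$ of the four factors of $F$ at $p_i$. The Euler--Jacobi formula says that $\sum_iG(p_i)/\mathcal J(p_i)=0$ whenever $\deg G\le2+3+2+3-5=5$. Hence no real quintic $G$ has signs $\sigma$ at the nodes.
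\end{remark}

\section{Computing the topology of $N$}\label{top}

\subsection{The curve $\Gamma$}
Let $\bar m_1=\{y=0\}$ and $\bar m_2=\{x=0\}$ in $\bar\Sigma$. Each is a circle which cuts $\bar\Sigma$ into two disks, each containing two corners. Put $d_1=3$ and $d_2=2$.

\begin{lemma}\label{slope}
The curve $\bar\Gamma$ is connected. It meets each disk bounded by $\bar m_i$ in $d_i$ parallel arcs, which separate the two corners in that disk. The surfaces $\Sigma_\pm$ are pairs of pants.
\end{lemma}

\begin{proof}
Identify $\bar\Sigma$ with the quotient of the torus $\R^2/2\Z^2$ by $\pm1$. The front copy of $K$ becomes $[0,1]^2$, and the adjacent unit squares are reflected images of the back copy. By \S\ref{quot}, we may arrange that $\{fg=0\}$ lifts to a grid of six vertical and four horizontal circles. We may also arrange that $\bar m_1$ lifts to two horizontal circles, and $\bar m_2$ to two vertical ones.

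Near a crossing, the equation $P_\nu=0$ reads
$$(f/f')\,(g/g')=-\nu\Im Z .$$
Here $f/f'$ and $g/g'$ are increasing local coordinates in $x$ and $y$, centered at the crossing. On the front, the smoothing therefore joins the left branch to the upper one, and the lower branch to the right one. On the back the sign is reversed, but the back is reflected when unfolded. So all crossings in the torus are smoothed in the same way, and the lift of $\bar\Gamma$ consists of staircases rising to the right.

The total homology class of these staircases is $(4,6)$. Hence there are two of them, each of class $(2,3)$. The map $-1$ reverses their direction and has no fixed point on them, so it exchanges them. Thus $\bar\Gamma$ is connected.

The curve $\bar\Gamma$ meets $\bar m_1$ in six points and $\bar m_2$ in four. In the torus all these intersections have the same sign, so there is no bigon free of corners. Each arc therefore separates the two corners of its disk, and disjoint arcs with this property are parallel.

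The sign of $P_\nu$ at a corner is the sign of $x$. So $\bar\Sigma_+$ is a disk containing the two right corners. The branch circle $\{Z=0\}$ crosses this disk in opposite directions at those corners. Hence $\bar\Gamma$ has linking number zero with the branch circle, and lifts to three curves. Since $\chi(\Sigma_\pm)=-1$, both sides are pairs of pants.
\end{proof}

\subsection{The handlebodies}
Use $(C,\Im Z,x,y)$ as coordinates on $\C\times\R^2$, and let $\R_{>0}$ act with weights $(2,2,1,1)$. Each nonzero orbit meets both $S^3/\Z_3$ and the round sphere exactly once. This identifies $\bar H_1$ with the hemisphere $\{C\ge0\}$.

The branch locus in $\bar H_1$ becomes two arcs in the equatorial disk $\{\Im Z=0\}$. They are separated by the disk $\{y=0\}$, whose boundary is $\bar m_1$. So this disk cuts $\bar H_1$ into two balls, each containing one unknotted arc. The same holds for $\bar H_2$ and the disk $\{x=0\}$.

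Passing to the triple cover, $H_i$ is a handlebody made of two balls glued along three meridian disks. The boundaries of these disks cut $\Sigma$ into two pairs of pants. By Lemma \ref{slope}, in each of them $\Gamma$ consists of $d_i$ parallel arcs joining each pair of boundary circles.

\begin{lemma}\label{handle}
For $i=1,2$ the following hold.
\begin{enumerate}
\item Every essential disk in $H_i$ meets $\Gamma$ in at least $2d_i$ points.
\item In $\pi_1(H_i)$, the components of $\Gamma$ are nontrivial, are not proper powers, and are pairwise nonconjugate, even up to inversion.
\item Let $A\subset H_i$ be a properly embedded incompressible annulus with $\partial A\cap\Gamma=\emptyset$. Then both circles of $\partial A$ are parallel to the same component of $\Gamma$, and $A$ is parallel to the annulus they bound in $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Make $\Gamma$, the three meridians and the boundary of the given disk $D$ geodesic in a hyperbolic metric on $\Sigma$. If $\partial D$ crosses no meridian, it is one of them, and it meets $\Gamma$ in $2d_i$ points. Otherwise, consider the arcs in which $D$ meets the meridian disks. Two outermost ones cut off disjoint subarcs of $\partial D$. Each subarc is an essential arc in a pair of pants, with both ends on one boundary circle. It separates the other two circles, so it crosses the $d_i$ arcs of $\Gamma$ joining them.

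(2) The orbifold group of $\bar H_i$ is $\mathcal G=\langle a\rangle*\langle b\rangle=\Z_3*\Z_3$, and $\pi_1(H_i)$ is a normal subgroup of index three. By Lemma \ref{slope}, $\bar\Gamma$ is represented by a cyclically reduced word $W$ with $2d_i$ syllables, one for each arc. The components of $\Gamma$ are represented by $W$, $aWa^{-1}$ and $a^2Wa^{-2}$.

Since $\bar\Gamma$ separates, it traverses adjacent parallel arcs in opposite directions. So both $a$ and $a^{-1}$ occur in $W$. As $d_i$ is prime, a proper root of $W$ would have two syllables, and this would force all exponents of $a$ to agree. Thus $W$ is not a proper power in $\mathcal G$.

Consider the stabilizer of the axis of $W$ in the Bass--Serre tree. It acts faithfully on the axis and has no element of order two. So it is infinite cyclic, generated by $W$, and in particular it lies in $\pi_1(H_i)$. A conjugacy in $\pi_1(H_i)$ between two different components, or between one and the inverse of another, would give an element of this stabilizer outside $\pi_1(H_i)$.

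(3) An essential simple closed curve in a pair of pants is parallel to a boundary circle. So (2) gives the first claim, and $\partial A$ bounds an annulus $A'\subset\Sigma$. The torus $A\cup A'$ bounds an irreducible region whose fundamental group injects into a free group. This region is therefore a solid torus. The core of $A$ is not a proper power, so it generates the fundamental group of the solid torus. Hence $A$ is parallel to $A'$.
\end{proof}

\subsection{Hyperbolicity}\label{hyp}
We use Thurston's theorem \cite{Th} in the following form. \emph{Let $Y$ be a compact orientable irreducible 3-manifold with nonempty incompressible boundary, each component having genus at least two. If $Y$ contains no essential annulus or torus, then it has a hyperbolic metric with totally geodesic boundary.} The argument below is of the kind introduced by Myers \cite{My}. Related cyclic covers appear in \cite{PZ}.

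\begin{prop}\label{Nhyp}
$N$ is a closed hyperbolic 3-manifold.
\end{prop}

\begin{proof}
The boundary of $Y$ consists of two copies of $\Sigma_-$ and has genus two. By Lemma \ref{handle}(1), a disk in $H_i$ meeting $\Gamma$ in at most two points is inessential. Hence $\Sigma_+$ is incompressible and boundary-incompressible in $Y$, and $Y$ is irreducible.

Suppose $S\subset Y$ is an essential disk, annulus or torus. Isotope it to meet $\Sigma_+$ in as few components as possible. These components are then essential in both surfaces. If $S$ is a disk, it misses $\Sigma_+$, which contradicts Lemma \ref{handle}(1).

Suppose $S$ is an annulus meeting $\Sigma_+$ in arcs. The arcs cut $S$ into rectangles, lying alternately in $H_1$ and $H_2$. A rectangle in $H_1$ meets $\Gamma$ in $4<2d_1$ points, so its boundary bounds a disk in $\Sigma$. Two arcs of $\Gamma$ cut this disk into three pieces. If the outer pieces lie in $\Sigma_+$, then an arc of $S\cap\Sigma_+$ is inessential in $\Sigma_+$. If they lie in $\Sigma_-$, the rectangle is parallel to a band in $\Sigma_+$, and an isotopy removes two arcs. Both are contradictions.

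In the remaining case $S\cap\Sigma_+$ consists of circles, or is empty. A handlebody contains no essential torus, so the pieces of $S$ are annuli as in Lemma \ref{handle}(3). A piece with both boundary circles in $\Sigma_+$ is parallel into $\Sigma_+$, and could be removed. So $S$ is an annulus with one or two pieces. If there is one piece, it is parallel into $\Sigma_-$. If there are two, they are parallel to annuli containing the same component of $\Gamma$, and the two regions of parallelism fit together. In both cases $S$ is parallel into $\partial Y$, a contradiction.

Thus $Y$ is hyperbolic with totally geodesic boundary, and its double $N$ is hyperbolic.
\end{proof}

\section{Construction of the Ricci-flat metric on $X_t$}\label{metric}

From now on $(F,N_0)$ is any admissible pair, $t=i\tau$ with $\tau>0$ small, and $\iota$ denotes complex conjugation.

\subsection{Normal form at the nodes}\label{normal}
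The hyperplane class of $X_0$ contains a unique singular Ricci-flat metric $\omega_0$ with bounded potentials \cite{EGZ}. By uniqueness, $\iota^*\omega_0=-\omega_0$. The theorem of Hein and Sun \cite[Theorem 1.4]{HS}, applied to a smoothable nodal Calabi--Yau threefold, says the following. \emph{There is $\lambda>0$ and, for each node, a biholomorphism of germs $(X_0,p_i)\cong(V_0,0)$ under which $\omega_0-dd^c(r^2)=O(r^\lambda)$, with all derivatives.} We need a version adapted to $F$ and $\iota$.

\begin{lemma}\label{nf}
After decreasing $\lambda$ so that $\lambda\le1$, there exist:
\begin{enumerate}
\item holomorphic coordinates $w$ near each $p_i$, in which $F=q(w)$ and $\iota(w)=\bar w$;
\item a smooth closed real $(1,1)$-form $\varpi$ on $\CP^4$ in the hyperplane class, which vanishes near the nodes and satisfies $\iota^*\varpi=-\varpi$;
\item an $\iota$-invariant function $\varphi$ on the smooth part of $X_0$, such that $\omega_0=\varpi+dd^c\varphi$ and $\varphi=c_ir^2+O(r^{2+\lambda})$ near $p_i$, with $c_i>0$.
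\end{enumerate}
\end{lemma}

\begin{proof}
First work in the Hein--Sun chart. Write $\omega_0=dd^c(r^2+\psi)$ with $\psi$ bounded. Decrease $\lambda$ so that $2+\lambda$ is not the degree of a homogeneous harmonic function on the cone. We have $\Delta\psi=O(r^\lambda)$. Separation of variables then gives $\psi=h+O(r^{2+\lambda})$, where $h$ is a finite sum of homogeneous harmonic functions of degree less than $2+\lambda$. Since $dd^ch=O(r^\lambda)$, homogeneity forces $dd^ch=0$. The cone is normal and its link is simply connected, so $h$ is the real part of a holomorphic function on the ambient space. We may therefore drop $h$.

Next choose real analytic Morse coordinates for $F$ and complexify them. In these coordinates the Hein--Sun chart extends to a germ of a biholomorphism of $\C^4$. Replacing it by its linear part changes $r^2$ by $O(r^{7/2})$. After a further linear change we obtain coordinates $\zeta$ in which $F=\sum\zeta_j^2$, the map $\iota$ is antilinear, and $\omega_0$ has a potential $c_i|\zeta|^{4/3}+O(r^{2+\lambda})$.

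Comparing leading terms in $\iota^*\omega_0=-\omega_0$ shows that $\iota$ preserves $|\zeta|$ on the cone. A Hermitian form vanishing on the cone is zero, so $\iota$ preserves $|\zeta|$ on $\C^4$. Thus $\iota(\zeta)=S\bar\zeta$, where $S$ is both unitary and complex orthogonal. So $S$ is real orthogonal, and $S^2=1$. Since $p_i$ has index $2$, a real orthogonal change of coordinates makes $S=\operatorname{diag}(1,1,-1,-1)$. Now put $w=(\zeta_1,\zeta_2,-i\zeta_3,-i\zeta_4)$.

Finally, subtract from the Fubini--Study form the $dd^c$ of cut-off local potentials near the nodes. Choose these potentials so as to absorb the pluriharmonic terms. This gives $\varpi$ and $\varphi$, and we average them under $\iota$.
\end{proof}

Near $p_i$ we have $\Omega_t=h_i(w)\,\Omega_t^{loc}$, where $h_i$ is holomorphic and independent of $t$, and $h_i(0)$ is real and nonzero. Extend $r$ to a smooth positive function on the complement of the nodes in $\CP^4$. Extend the maps \eqref{Phi} to embeddings $\Phi_t\colon X_0\cap\{r\ge2s\}\to X_t$, which depend smoothly on $\tau$ away from the nodes and start at the identity. Under $\Phi_t$, the complex structures and holomorphic volume forms differ by $O((s/r)^3)$.

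\subsection{Weighted estimates}
For a tensor $T$, define the weighted H\"older norm
$$\|T\|_{\ell,\mu}=\sup\ r^{-\mu}\Big(\sum_{j\le\ell}r^j|\nabla^jT|+r^{\ell+\frac12}[\nabla^\ell T]_{\frac12}\Big),$$
where the H\"older seminorm is taken over balls of radius comparable to $r$. Set
$$R=s^{3/(3+\lambda)},\qquad E(r)=\min\{r^\lambda,(s/r)^3\},\qquad e=R^{\frac94+\lambda}.$$
The two terms in $E$ agree at $r=R$, and $r^{9/4}E$ is largest there. Hence
\begin{equation}\label{small}
T=O(E)\ \Longrightarrow\ \|T\|_{\ell,-\frac94}\lesssim e,\qquad\qquad \varepsilon:=e\,s^{-\frac94}=s^{\frac{3\lambda}{4(3+\lambda)}}\to0 .
\end{equation}
In particular, $\|\psi\|_{\ell+2,-\frac14}\lesssim e$ implies that $\nabla^2\psi$ has size at most a constant times $\varepsilon$ everywhere.

Call a family $M_t$ of closed connected Riemannian $m$-manifolds, with weight functions $s\lesssim r\lesssim1$, a \emph{glued family} if two conditions hold. First, $\operatorname{vol}\{r\le a\}\lesssim a^m$. Second, for any $t_n\to0$ and $x_n\in M_{t_n}$, the manifolds based at $x_n$ and rescaled by $r(x_n)^{-1}$ subconverge smoothly to one of the following, with $r$ playing the role of the radial coordinate:
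\begin{itemize}
\item[(i)] the connected smooth part of a compact space with conical singularities, if $r(x_n)$ stays bounded below;
\item[(ii)] a Riemannian cone without its vertex, if $s\ll r(x_n)\ll1$;
\item[(iii)] a complete asymptotically conical manifold, if $r(x_n)\lesssim s$.
\end{itemize}

\begin{lemma}\label{linear}
Let $M_t$ be a glued family with $m\ge3$, and let $t$ be small. Every function $h$ of finite norm can be written uniquely as $h=\Delta\psi+\theta$, with $\int\psi=0$ and $\theta$ constant. Moreover
$$\|\psi\|_{\ell+2,-\frac14}+|\theta|\lesssim\|h\|_{\ell,-\frac94}.$$
\end{lemma}

\begin{proof}
The constant $\theta$ is the mean of $h$. It satisfies the bound because $\int r^{-9/4}\lesssim1$. So we may assume $\theta=0$. By Schauder estimates it suffices to bound $\sup r^{1/4}|\psi|$.

If the bound fails, there are functions $\psi_n$ with $\|\Delta\psi_n\|_{\ell,-\frac94}\to0$ and $\sup r^{1/4}|\psi_n|=1$, the supremum being attained at $x_n$. Rescale and pass to a limit. We get a nonzero harmonic function $\psi=O(r^{-1/4})$ on one of the three limit spaces.

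In case (i), the boundary term in Green's formula is $O(r^{m-5/2})$, which tends to zero. So $\psi$ is constant. Its integral vanishes by dominated convergence, so $\psi=0$. In case (ii), homogeneous harmonic functions have degree at least $0$ or at most $2-m\le-1$, so separation of variables gives $\psi=0$. In case (iii), $\psi=0$ by the maximum principle. Each case is a contradiction.
\end{proof}

We apply the lemma to equations of the form
\begin{equation}\label{fix}
\Delta\psi+\theta=\mathcal N(\psi).
\end{equation}
Suppose that $\|\mathcal N(0)\|_{\ell,-\frac94}\lesssim e$. Suppose also that, on each ball of radius a fixed multiple of $e$ in the norm $\|\cdot\|_{\ell+2,-\frac14}$, the map $\mathcal N$ has Lipschitz constant $\lesssim\varepsilon$. Then for small $t$, the contraction mapping principle gives a solution with $\|\psi\|_{\ell+2,-\frac14}\lesssim e$.

\subsection{The metric}
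Let $\chi$ be a cut-off function of $r/R$, equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$. On $X_t$ define
$$\widetilde\varphi=\chi\,c_i\varphi_t+(1-\chi)\,\varphi\circ\Phi_t^{-1},\qquad \widetilde\omega=\varpi+dd^c\widetilde\varphi .$$

\begin{prop}\label{ricci}
For any fixed $\ell$ and all small $t$, we have $\omega_t=\widetilde\omega+dd^c\psi_t$ with $\|\psi_t\|_{\ell+2,-\frac14}\lesssim e$.
\end{prop}

\begin{proof}
On $\{R\le r\le2R\}$, the two potentials being interpolated are both $c_ir^2+O(R^{2+\lambda})$, by \eqref{stenzel} and Lemma \ref{nf}. So for $r\le2R$, the form $\widetilde\omega$ is within $O(E)$ of $c_i\,dd^c\varphi_t$. For $r\ge R$, it is within $O(E)$ of $(\Phi_t^{-1})^*\omega_0$. In particular $\widetilde\omega$ is K\"ahler, and $(X_t,\widetilde\omega)$ is a glued family with $m=6$.

Write $\omega_0^3=c_0\,i\,\Omega_0\wedge\overline\Omega_0$, and put
$$h=\log\frac{\widetilde\omega^3}{c_0\,i\,\Omega_t\wedge\overline\Omega_t}.$$
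For $r\le R$ we have $h=-\log|h_i(w)/h_i(0)|^2=O(r^{3/2})$. For $r\ge R$, comparison with $\omega_0$ gives $h=O(E)$. Thus $h=O(E)$ everywhere.

Now consider the equation
$$\log\frac{(\widetilde\omega+dd^c\psi)^3}{\widetilde\omega^3}+\theta=-h .$$
The linear part of the logarithm is a constant multiple of $\Delta\psi$, and the remainder is at least quadratic in $dd^c\psi$. By \eqref{small}, this is an equation of the form \eqref{fix} satisfying the stated hypotheses. Its solution defines a Ricci-flat K\"ahler form in the hyperplane class, which must be $\omega_t$.
\end{proof}

\section{Construction of $N(\sigma)\subset X_t$}\label{slag}

\subsection{The approximate solution}
Fix $\sigma$. For each node choose a path $\gamma_i$ in the $u$-plane as follows. It agrees with the horizontal ray $\gamma_{\sigma_i}$ while $r\le R$. It then moves to the line $\Im u=\tau/2$, with slope $O(\tau/R^3)$, and reaches that line before $r=2R$. By the last paragraph of \S\ref{local}, $L_{\gamma_i}$ agrees from there on with $\Phi_t(N_0)$.

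So the solid tori $L_{\gamma_i}$ and $\Phi_t(N_0)\cap\{r\ge2R\}$ fit together to form a closed embedded submanifold $L\subset X_t$. By construction $L\cong N(\sigma)$.

Give $L$ the metric induced by $\omega_t$. By Proposition \ref{ricci}, it is a glued family with $m=3$. The limit spaces are $N_0$ minus its nodes, the real cone, and $L_{\gamma_\pm}$. This is where the connectedness in the definition of admissibility is used. The same three limits show that $L$ has a tubular neighborhood of width comparable to $r$, with uniformly bounded geometry at that scale.

\begin{lemma}\label{approx}
$\Re\Omega_t$ orients $L$, and $\arg(\Omega_t|_L)=O(E)$. Moreover $\omega_t|_L=d\beta$, where $\|\beta\|_{\ell+1,-\frac54}\lesssim e$.
\end{lemma}

\begin{proof}
For $r\le R$, Lemma \ref{paths} shows that $\Omega_t^{loc}|_L$ is real. So the argument, modulo $\pi$, is $\arg h_i(w)=O(r^{3/2})$. For $R\le r\le2R$, the slope of $\gamma_i$ contributes a further $O((s/R)^3)$. For $r\ge2R$ the argument is $O((s/r)^3)$, because $\Omega_0|_{N_0}$ is real. This proves the first two claims.

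The form $\varpi$ vanishes on $N_0$, and vanishes identically near the nodes. The homotopy formula for the family $\Phi_t$ therefore gives $\varpi|_L=d\beta_0$, where $\beta_0=O(\tau)$ is supported away from the nodes.

By Lemma \ref{paths}, $c_i\,d^c\varphi_t|_{L_{\gamma_i}}=db_i$ for a function $b_i$ of $u$. Normalize $b_i$ to vanish at $r=R$. By \eqref{dc}, on $\{R\le r\le2R\}$ we have $db_i=O(rE)$, and hence $b_i=O(r^2E)$. Put
$$\beta=\beta_0+d^c(\widetilde\varphi+\psi_t)|_L-\sum_id(\chi\,b_i).$$
Then $d\beta=\omega_t|_L$.

We claim that $\beta-d^c\psi_t|_L=O(rE)$. For $r\le R$ this form is zero. For $R\le r\le2R$, use the bounds on $b_i$ together with $\widetilde\varphi-c_i\varphi_t=O(R^{2+\lambda})$. For $r\ge2R$, use that $d^c\varphi|_{N_0}=0$, since $\varphi$ is $\iota$-invariant, and that $\Phi_t$ changes the complex structure by $O((s/r)^3)$. The bound on $\beta$ now follows from \eqref{small} and Proposition \ref{ricci}.
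\end{proof}

\subsection{The perturbation}

\begin{thm}\label{main}
For small $\tau>0$, the submanifold $L$ is isotopic to an embedded special Lagrangian in $(X_{i\tau},\omega_{i\tau})$.
\end{thm}

\begin{proof}
Put $B=\omega_t|_L$. By Lemma \ref{approx} and \eqref{small}, both $B$ and $\arg(\Omega_t|_L)$ are $O(\varepsilon)$. So $V\mapsto\omega_t(V,\cdot)|_{TL}$ identifies the normal bundle of $L$ with $T^*L$.

Pull back $\omega_t$ to $T^*L$ by the normal exponential map. Along the zero section, the result differs from $\omega_{can}+\operatorname{pr}^*B$ by $O(\varepsilon)$, and the two forms have the same restriction to $L$. Moser's argument, with the fiberwise radial primitive, gives a tubular neighborhood $\Psi$ of $L$ with
$$\Psi^*\omega_t=\omega_{can}+\operatorname{pr}^*B .$$
Along $L$, the derivative of $\Psi$ is within $O(\varepsilon)$ of that of the exponential map. The construction is local and invariant under rescaling. So $\Psi$ is defined on covectors of length at most a fixed multiple of $r$, with uniform bounds at that scale.

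For a small 1-form $\alpha$, let $L_\alpha$ be the image under $\Psi$ of its graph. Then $\omega_t$ restricts to $L_\alpha$ as $B+d\alpha$. Therefore $L_{d\xi-\beta}$ is Lagrangian for every small function $\xi$. It remains to make the phase constant.

Let $\Theta(\alpha)$ be the argument of $\Omega_t$ on $L_\alpha$. Its value at a point is a smooth function of $\alpha/r$ and $\nabla\alpha$ at that point, with uniform bounds. Let $V$ be the deformation vector field corresponding to $\alpha$. By Cartan's formula,
$$D\Theta_0(\alpha)=\Im\frac{d(i_V\Omega_t)|_L}{\Omega_t|_L}.$$
For a Lagrangian plane and a normal vector $V$, linear algebra gives
$$i_V\Omega_t|_L=\pm i\,\frac{\Omega_t|_L}{\operatorname{vol}_L}\,{*\alpha},$$
and in that case the ratio $\Omega_t|_L/\operatorname{vol}_L$ has constant modulus, since $\omega_t$ is Ricci-flat. Our $L$ is Lagrangian of phase zero up to $O(\varepsilon)$, and $V$ is normal up to relative error $O(\varepsilon)$. Hence
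$$D\Theta_0(\alpha)=\pm d^*\alpha+O(\varepsilon)\cdot\nabla\alpha+O(\varepsilon/r)\cdot\alpha .$$

So we may write $\Theta(\alpha)=\Theta(0)\pm d^*\alpha+\mathcal Q(\alpha)$, with $\mathcal Q(0)=0$. The remainder consists of the two error terms above and terms at least quadratic in $(\alpha/r,\nabla\alpha)$. For forms $\alpha,\alpha'$ whose norms $\|\cdot\|_{\ell+1,-\frac54}$ are $\lesssim e$, it follows from \eqref{small} that
$$\|\mathcal Q(\alpha)-\mathcal Q(\alpha')\|_{\ell,-\frac94}\lesssim\varepsilon\,\|\alpha-\alpha'\|_{\ell+1,-\frac54}.$$

By Lemma \ref{approx}, $\Theta(0)$ and $d^*\beta$ have norm $\|\cdot\|_{\ell,-\frac94}\lesssim e$. Thus the equation
$$\Theta(d\xi-\beta)=\text{constant}$$
has the form \eqref{fix} and satisfies its hypotheses. It has a solution with $\|\xi\|_{\ell+2,-\frac14}\lesssim e$. Only finitely many derivatives of the metric were used, and Proposition \ref{ricci} supplies them.

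The form $d\xi-\beta$ has length $\lesssim\varepsilon r$, so $L_{d\xi-\beta}$ is embedded and isotopic to $L$. It is Lagrangian with constant phase, and it is smooth by elliptic regularity.
\end{proof}

There are finitely many sign vectors, so one bound on $\tau$ works for all of them. This proves Theorem B.

\subsection{Proof of Theorem A}\label{proofA}
Apply Theorem B to the pair of Proposition \ref{F}. By Proposition \ref{Nhyp}, we obtain a smooth quintic $X_{i\tau}$ containing an embedded special Lagrangian diffeomorphic to the closed hyperbolic manifold $N$.

Now vary the quintic. The Ricci-flat form and the holomorphic volume form vary smoothly. The K\"ahler form remains exact on $N$, because its class stays the hyperplane class, and its primitive can be taken small. The proof of Theorem \ref{main} then applies on the fixed compact manifold $N$, with no weights; this is McLean's deformation argument \cite{Mc}. So the special Lagrangian persists in all nearby quintics. \qed

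\begin{thebibliography}{EGH}

\bibitem[An]{An} H. Anciaux, \emph{Special Lagrangian submanifolds in the complex sphere}, Ann. Fac. Sci. Toulouse Math. 16 (2007).

\bibitem[BR]{BR} O. Biquard and Y. Rollin, \emph{Smoothing singular constant scalar curvature K\"ahler surfaces and minimal Lagrangians}, Adv. Math. 285 (2015).

\bibitem[Bru]{Bru} L. Brusotti, \emph{Sulla ``piccola variazione'' di una curva piana algebrica reale}, Rend. Accad. Lincei 30 (1921).

\bibitem[Bry]{Bry} R. Bryant, \emph{Some examples of special Lagrangian tori}, Adv. Theor. Math. Phys. 3 (1999).

\bibitem[CdO]{CdO} P. Candelas and X. de la Ossa, \emph{Comments on conifolds}, Nuclear Phys. B 342 (1990).

\bibitem[Ch]{Ch} Y.-M. Chan, \emph{Simultaneous desingularizations of Calabi--Yau and special Lagrangian 3-folds with conical singularities}, arXiv:math/0606399; see also Parts I and II in Ann. Global Anal. Geom. 35 (2009).

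\bibitem[CPS]{CPS} S.-K. Chiu, D. Platt and C. Spicer, \emph{Nowhere-vanishing harmonic 1-forms on real loci of K3-fibred Calabi--Yau 3-folds}, arXiv:2606.31224.

\bibitem[EGH]{EGH} Y. Eliashberg, A. Givental and H. Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal., Special Volume (2000).

\bibitem[EGZ]{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Ha1]{Ha1} S. Haney, \emph{Cusped hyperbolic Lagrangians as mirrors to lines in three-space}, arXiv:2402.03296.

\bibitem[Ha2]{Ha2} S. Haney, \emph{Open enumerative mirror symmetry for lines in the mirror quintic}, arXiv:2411.07894.

\bibitem[HS]{HS} H.-J. Hein and S. Sun, \emph{Calabi--Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017); arXiv:1607.02940.

\bibitem[Im]{Im} Y. Imagi, \emph{Example of compact special Lagrangians with a stable singularity}, arXiv:1601.02084.

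\bibitem[IM]{IM} M. Ionel and M. Min-Oo, \emph{Cohomogeneity one special Lagrangian 3-folds in the deformed and the resolved conifolds}, Illinois J. Math. 52 (2008).

\bibitem[J]{J} J. Johns, \emph{The Picard--Lefschetz theory of complexified Morse functions}, arXiv:0906.1218.

\bibitem[Jo]{Jo} D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities, III and IV}, Ann. Global Anal. Geom. 26 (2004).

\bibitem[Kh]{Kh} V. Kharlamov, \emph{Vari\'et\'es de Fano r\'eelles (d'apr\`es C. Viterbo)}, Ast\'erisque 276 (2002).

\bibitem[MR]{MR} C. Y. Mak and H. Ruddat, \emph{Tropically constructed Lagrangians in mirror quintic threefolds}, arXiv:1904.11780.

\bibitem[Mc]{Mc} R. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998).

\bibitem[My]{My} R. Myers, \emph{Simple knots in compact, orientable 3-manifolds}, Trans. Amer. Math. Soc. 273 (1982).

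\bibitem[PZ]{PZ} L. Paoluzzi and B. Zimmermann, \emph{On a class of hyperbolic 3-manifolds and groups with one defining relation}, Geom. Dedicata 60 (1996).

\bibitem[Sp]{Sp} C. Spotti, \emph{Deformations of nodal K\"ahler--Einstein del Pezzo surfaces with discrete automorphism groups}, J. Lond. Math. Soc. 89 (2014).

\bibitem[St]{St} M. Stenzel, \emph{Ricci-flat metrics on the complexification of a compact rank one symmetric space}, Manuscripta Math. 80 (1993).

\bibitem[Th]{Th} W. Thurston, \emph{Three dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982).

\bibitem[W]{W} J. Walcher, \emph{On the arithmetic of D-brane superpotentials. Lines and conics on the mirror quintic}, arXiv:1201.6427.

\end{thebibliography}

\end{document}
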